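\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\p}{{\bf p}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Sharp Strichartz estimates for the Dirac--Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the global $L^p_tL^q_x$ Strichartz estimates, $2\le p<\infty$, satisfied by the $3d$ Dirac--Coulomb flow on its continuous subspace, for every mass $m\ge0$ and every charge $0<|\nu|<1$. They are exactly the estimates of the free flow with $q<3/(1-\sqrt{1-\nu^2})$. No angular average or angular regularity is needed, and the threshold at which the eigenvalues accumulate is included. The proof compares the flow with a scalar model whose partial wave series can be summed in closed form.
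\end{abstract}
\maketitle

\section{Introduction}

The Coulomb potential is a scaling critical, long range perturbation of the Dirac operator, so the usual perturbative proofs of dispersive estimates do not apply to it. We study the system
\begin{equation}\label{eq}
\begin{cases}
i\partial_tu=\D_\nu u,\quad u:\R_t\times\R^3_x\to\C^4,\\
u(0,x)=u_0(x),
\end{cases}
\qquad \D_\nu=-i\alpha\cdot\nabla+m\beta-\frac{\nu}{|x|},
\end{equation}
where $\alpha_j,\beta$ are the Dirac matrices, $m\ge0$, $0<|\nu|<1$, and $\D_\nu$ denotes the distinguished self-adjoint extension.

For $m=0$, local smoothing was proved in \cite{CS}, and Strichartz estimates with angular averaging or loss of angular derivatives in \cite{CSZ,Da}. For $m>0$, Cacciafesta, Danesi and S\'er\'e \cite[Theorem 1.3]{CDS} obtained estimates in the averaged norms $L^p_tL^q_{r^2dr}L^2_\omega$, for $-\sqrt{15}/4<\nu<0$ and data of positive energy. Their companion result on the Aharonov--Bohm field has since been followed by estimates in the full norms $L^p_tL^q_x$ \cite{CDYZ}. For the Coulomb potential we know of no such estimates, even when $m=0$.

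For the Schr\"odinger equation, Mizutani \cite{Mi} proved the full set of Strichartz estimates with a repulsive Coulomb potential. Attractive potentials are treated in dimension one in \cite{HT}. In dimension three, Gao, Jia and Zhang \cite{GJZ} showed that the sharp long time $L^1\to L^\infty$ decay in the attractive case is only $|t|^{-1}$.

Here we remove the angular average, the projection on positive energies and the bound $\sqrt{15}/4$ from the result of \cite{CDS}, and we show that the resulting estimates are optimal.

\subsection{Preliminaries: partial wave decomposition}
We recall from \cite[Section 4.6]{Th} that $L^2(\mathbb S^2;\C^4)$ has an orthonormal basis $\Xi^\pm_{k,j}$, with $k\in\Z^*$ and $j=-|k|+\frac12,\dots,|k|-\frac12$. The components of $\Xi^\pm_{k,j}$ are spherical harmonics of degree
\[
\ell_k^\pm=|k\pm\tfrac12|-\tfrac12 .
\]
On spinors $r^{-1}(f^+(r)\Xi^+_{k,j}+f^-(r)\Xi^-_{k,j})$, with $(f^+,f^-)\in L^2(dr)^2$, the operator $\D_\nu$ acts as
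\[
d_k=\begin{pmatrix} m-\frac\nu r&-\frac d{dr}+\frac kr\\[2pt] \frac d{dr}+\frac kr&-m-\frac\nu r\end{pmatrix}.
\]
We set $\gamma_k=\sqrt{k^2-\nu^2}$. The distinguished extension selects the solutions of $d_k\psi=E\psi$ that behave like $r^{\gamma_k}$ at the origin.

\subsection{Main results}\

{\bf Functional setting and notations.} Time norms are taken over $\R$, and $x=r\omega$. We let $\Pi_c=\chi_{\{|E|>m\}}(\D_\nu)$ be the projection on the continuous subspace; it is the identity if $m=0$. We write $\p=\sqrt{E^2-m^2}$ and
\[
q(\nu)=\frac3{1-\sqrt{1-\nu^2}},\quad s_0=\frac32-\frac2p-\frac3q,\quad s_1=\frac32-\frac1p-\frac3q,\quad s_2=\frac12+\frac1p-\frac1q .
\]

\begin{theorem}[Massive case]\label{T1}
Let $m>0$, $0<|\nu|<1$, $2\le p<\infty$, $2\le q\le\infty$ and $s\in\R$. The estimate
\begin{equation}\label{main}
\|e^{-it\D_\nu}\Pi_cu_0\|_{L^p_tL^q_x}\le C\||\D_\nu|^s\Pi_cu_0\|_{L^2}
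\end{equation}
holds if and only if
\[
\frac2p+\frac3q\le\frac32,\qquad q<q(\nu),\qquad s\ge\max(s_1,s_2).
\]
\end{theorem}

\begin{theorem}[Massless case]\label{T2}
Let $m=0$, and let $\nu,p,q,s$ be as above. Then \eqref{main} holds if and only if
\[
\frac1p+\frac1q\le\frac12,\qquad q<q(\nu),\qquad s=s_1 .
\]
\end{theorem}

Along the way we extend the averaged estimates themselves to the whole continuous spectrum and to all subcritical charges.

\begin{theorem}[Generalized Strichartz estimates]\label{T3}
Let $m>0$, $0<|\nu|<1$, $2\le p<\infty$, $2\le q<q(\nu)$ and $\frac1p+\frac2q<1$. Put $u_0^{low}=\chi_{(m,m+1]}(|\D_\nu|)u_0$ and $u_0^{high}=\Pi_cu_0-u_0^{low}$. Then
\[
\|e^{-it\D_\nu}\Pi_cu_0\|_{L^p_tL^q_{r^2dr}L^2_\omega}\le C\|\p(\D_\nu)^{\min(s_0,0)}u_0^{low}\|_{L^2}+C\||\D_\nu|^{s_1}u_0^{high}\|_{L^2}.
\]
If $u_0$ has spectral support in $\{\nu E<0\}$, then $\min(s_0,0)$ can be replaced by $s_0$.
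\end{theorem}

\begin{remark}
By Hardy's inequality and interpolation, the right side of \eqref{main} is bounded by $C\|u_0\|_{H^s}$ when $0\le s\le1$. In particular, for $m>0$ and $0<|\nu|<\sqrt3/2$ we obtain the endpoint estimate
\[
\|e^{-it\D_\nu}\Pi_cu_0\|_{L^2_tL^6_x}\le C\|u_0\|_{H^{5/6}} .
\]
If $u_0$ has no component in the sectors $k=\pm1$, the proof gives all the estimates above with $q<q(\nu)$ replaced by $q<\infty$. We do not treat $|\nu|=1$, nor $p=\infty$, where the estimates are Sobolev embeddings.
\end{remark}

\begin{remark}
The setting of \cite[Theorem 1.3]{CDS} is the case $-\sqrt{15}/4<\nu<0$, $E>m$ of Theorem \ref{T3}. (We read the norms there with the three-dimensional exponents $s_0,s_1$ and the weight $\p^{s_0}$, which is what the argument of that paper produces.) The other threshold is excluded in \cite{CDS} because the generalized eigenfunctions do not obey Bessel type bounds there. They do obey bounds in terms of the local momentum $(\p^2+2|\nu E|/r)^{1/2}$, and these turn out to be sufficient.
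\end{remark}

{\bf Plan of the paper.} In Section \ref{S2} we express the flow through Coulomb wave functions of non-integer order and prove Theorem \ref{T3}. We also show that rounding the orders to integers produces an error which gains angular derivatives. In physics this rounding underlies the Furry--Sommerfeld--Maue approximation \cite[\S39]{BLP} and the symmetric Hamiltonian of \cite{BS}. In Section \ref{S3} we estimate the rounded flow with the formula of Hostler and Pratt \cite{HP,Ho}; an integral form of the same Green function is the starting point of \cite{GJZ}. Far from the origin we obtain the free decay rate. In the remaining region, where \cite{GJZ} indicates that this rate fails, we prove instead that dyadic shells are almost orthogonal. Section \ref{S4} contains the proofs of Theorems \ref{T1} and \ref{T2}. The estimates on special functions are proved in the appendix.

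\section{Angular averages: proof of Theorem \ref{T3}}\label{S2}

Charge conjugation preserves $|u(x)|$ and transforms $\D_\nu$ into $-\D_{-\nu}$. We therefore consider only energies $E>m$, but both signs of $\nu$. By scaling we take $m\in\{0,1\}$. Implicit constants depend only on $\nu,p,q$.

\subsection{Spectral theory}
For $\lambda>-1$ the regular Coulomb wave function is
\begin{gather*}
F_\lambda(\eta,\rho)=C_\lambda(\eta)\rho^{\lambda+1}e^{-i\rho}{}_1F_1(\lambda+1-i\eta,2\lambda+2,2i\rho),\\
C_\lambda(\eta)=\frac{2^\lambda e^{-\pi\eta/2}|\Gamma(\lambda+1+i\eta)|}{\Gamma(2\lambda+2)} .
\end{gather*}
We set
\[
\eta=-\frac{\nu E}{\p},\qquad \phi_\lambda(E,r)=\Big(\frac E\p\Big)^{1/2}F_\lambda(\eta,\p r).
\]
Primes on $\phi_\lambda$ denote $r$-derivatives. We use the following classical facts \cite[Chapters 13--14]{AS}. The function $\phi_\lambda$ is real and solves
\begin{equation}\label{ode}
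\phi_\lambda''+Q_\lambda\phi_\lambda=0,\qquad Q_\lambda=\p^2+\frac{2\nu E}r-\frac{\Lambda}{r^2},\qquad\Lambda=\lambda(\lambda+1).
\end{equation}
As $\rho\to\infty$,
\begin{equation}\label{asy}
F_\lambda=\sin(\rho-\eta\log2\rho+\vartheta_\lambda)+o(1),\qquad\vartheta_\lambda=\arg\Gamma(\lambda+1+i\eta)-\tfrac{\pi\lambda}2,
\end{equation}
and the same holds for $\partial_\rho F_\lambda$ with a cosine. Finally, for $\gamma>0$,
\begin{equation}\label{rec}
\phi_{\gamma-1}=\Big(\p^2+\frac{\nu^2E^2}{\gamma^2}\Big)^{-1/2}\Big(\phi_\gamma'+\Big(\frac\gamma r-\frac{\nu E}\gamma\Big)\phi_\gamma\Big).
\end{equation}

We also use the eigenfunction expansion of $d_k$ (see \cite{VGT} and \cite[\S36]{BLP}), called the relativistic Hankel transform in \cite{CDS}. Let $\psi_k(E,r)$ be the real solution of $d_k\psi=E\psi$ which is $r^{\gamma_k}$ times an entire function of $r$, normalized by
\begin{equation}\label{norm}
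\psi_k=(\pi\p)^{-1/2}\big(\sqrt{E+m}\,\sin\Theta,\ \sqrt{E-m}\,\cos\Theta\big)^T+o(1),\qquad r\to\infty,
\end{equation}
with a real phase $\Theta=\Theta_k(E,r)$. Then $c\mapsto\int_m^\infty\psi_k(E,\cdot)c(E)\,dE$ is an isometry from $L^2(dE)$ onto the range of $\chi_{(m,\infty)}(d_k)$, and it intertwines multiplication by $E$ with $d_k$.

The following decoupling is classical, see \cite{Bi}.

\begin{lemma}\label{Ldec}
Let $\lambda_k^\pm=\ell_k^\pm-(|k|-\gamma_k)$ and $\varepsilon_k=\nu\sgn(k)/(|k|+\gamma_k)$. Then
\[
\psi_k=b_k^+(E)\,\phi_{\lambda_k^+}\binom1{\varepsilon_k}+b_k^-(E)\,\phi_{\lambda_k^-}\binom{\varepsilon_k}1,\qquad |b_k^\pm(E)|\lesssim1 .
\]
\end{lemma}

\begin{proof}
The equation reads $\psi'=(\mathsf A/r+\mathsf B)\psi$ with
\[
\mathsf A=\begin{pmatrix}-k&\nu\\-\nu&k\end{pmatrix},\qquad\mathsf B=\begin{pmatrix}0&E+m\\m-E&0\end{pmatrix}.
\]
Since $\mathsf A^2=\gamma_k^2$, $\mathsf B^2=-\p^2$ and $\mathsf{AB}+\mathsf{BA}=-2\nu E$, we get
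\[
\psi''+\big(\p^2+2\nu E/r-(\gamma_k^2-\mathsf A)/r^2\big)\psi=0 .
\]
The two vectors in the statement are eigenvectors of $\mathsf A$, with eigenvalues $\mp\sgn(k)\gamma_k$. So the coordinates of $\psi_k$ in this basis solve \eqref{ode} with $\lambda=\lambda_k^\pm$. Being $r^{\gamma_k}$ times entire functions, they are multiples of $\phi_{\lambda_k^\pm}$. They are $O(|\psi_k|)$ because $|\varepsilon_k|\le|\nu|<1$. Comparing \eqref{asy} with \eqref{norm} gives the bound on $b_k^\pm$.
\end{proof}

All the orders that occur belong to $\mathcal L=\{\gamma_1-1\}\cup[0,\infty)$. Since $0\le|k|-\gamma_k\le1/|k|$, the pairs $(\lambda,\ell)=(\lambda_k^\pm,\ell_k^\pm)$ satisfy
\begin{equation}\label{close}
\lambda\in\mathcal L,\qquad\ell\in\{0,1,2,\dots\},\qquad0\le\ell-\lambda\le2/(\ell+1).
\end{equation}

\subsection{Localization in energy}\label{Sloc}
For $\mu\in2^\Z$ let $u_\mu$ be the part of the solution $u$ with energies in $[m+\mu,m+2\mu)$. The functions $e^{itm}u_\mu$ have dyadic Fourier supports in time. Let $Y$ be $L^q_x$ or $L^q_{r^2dr}L^2_\omega$, with $2\le p,q<\infty$. The Littlewood--Paley inequality in $t$ holds in $L^p_tY$, by Fubini's theorem if $p=q$ and by \cite{BCP} in general. With Minkowski's inequality it gives
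\[
\|u\|_{L^p_tY}^2\lesssim\sum_\mu\|u_\mu\|_{L^p_tY}^2 .
\]
So in all three theorems we may assume $u=u_\mu$. If $m=0$ we may also take $\mu=1$, by scaling. We set
\[
J=[m+\tfrac\mu2,m+4\mu],\qquad M=m+\mu,\qquad N=\sqrt{\mu M},\qquad\theta=\tfrac12-\tfrac1q .
\]
Then $M\ge1$ and $\mu\le N\le M$, and on $J$ we have $E\sim M$, $\p\sim N$. For \emph{high energies}, $\mu\ge1$, we have $\mu\sim N\sim M$. For \emph{low energies}, $\mu<1$, we have $m=1$, $M\le2$ and $N^2\sim\mu$. Note that
\[
s_0=3\theta-\tfrac2p,\qquad s_1=3\theta-\tfrac1p,\qquad s_2=\theta+\tfrac1p .
\]

If $1/p<\theta$, Bernstein's inequality in $t$ gives $\|u\|_{L^p_tY}\lesssim\mu^{\theta-1/p}\|u\|_{L^{1/\theta}_tY}$. This reduces each of the claimed estimates to the one for the pair $(1/\theta,q)$, for which $s_1=s_2$. From now on we may thus assume
\begin{equation}\label{range}
p\ge2,\qquad q<q(\nu),\qquad\theta\le1/p<2\theta .
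\end{equation}

For $c\in L^2(J)$ define
\[
T_\lambda c(t,r)=\int_Je^{-itE}\phi_\lambda(E,r)c(E)\,dE .
\]
Let $\mathcal K=L^2(J\times\mathbb S^2)$, and for $c\in\mathcal K$ let $c_\ell$ be its projection on the spherical harmonics of degree $\ell$. Once the sign of $k$ is fixed, $\ell_k^\pm$ determines $k$. Hence, by Lemma \ref{Ldec}, each component of $u$ is a sum of two functions of the form
\begin{equation}\label{rep}
\frac1r\sum_{\ell\ge0}\Big(T_{\lambda_\ell}c_\ell+\frac1{1+\ell}T_{\tilde\lambda_\ell}\tilde c_\ell\Big),\qquad\|c\|_{\mathcal K}+\|\tilde c\|_{\mathcal K}\lesssim\|u_0\|_{L^2}.
\end{equation}
Here $(\lambda_\ell,\ell)$ satisfies \eqref{close}, $\tilde\lambda_\ell\in\mathcal L$, and $c,\tilde c$ are supported in $m+\mu\le E\le m+2\mu$.

\subsection{Generalized Strichartz estimates (proof of Theorem \ref{T3})}
We introduce the local momentum, the time needed to cross a shell of radius $R$, and a weight which accounts for repulsion:
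\[
P(r)=\Big(N^2+\frac Mr\Big)^{1/2},\qquad\tau_R=\frac{MR}{P(R)},\qquad w_R=\begin{cases}1&\nu>0,\\\min(1,\mu R)&\nu<0.\end{cases}
\]
For $R\ge1/M$ we have $1/R\le P(R)\lesssim M$. We write
\[
\|y\|_R^2=\int_R^{2R}\big(|y|^2+P(R)^{-2}|y'|^2\big)\,dr .
\]
The next lemma is proved in Subsection \ref{A1}.

\begin{lemma}\label{Lode}
The following estimates hold uniformly in $\mu$, $E\in J$ and $\lambda\in\mathcal L$.
\begin{enumerate}
\item If $A\ge1$ and $r\le A/M$, then
\[
|\phi_\lambda|+r|\phi_\lambda'|\le C_A\,w_{1/M}(2+\lambda)^{-1}(Mr)^{\min(1,\lambda+1)} .
\]
\item If $R\ge1/M$, then $\|\phi_\lambda\|_R^2\lesssim w_R\tau_R$.
\item If $R\ge1/M$ and \eqref{close} holds, then $\|\phi_\lambda-\phi_\ell\|_R^2\lesssim(1+\ell)^{-2}\tau_R$.
\end{enumerate}
\end{lemma}

The charge $\nu E$ in \eqref{ode} depends on the energy, so $T_\lambda$ is not a unitary transform. It is nevertheless bounded.

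\begin{lemma}\label{Len}
For $\lambda\in\mathcal L$ we have $\|T_\lambda c\|_{L^\infty_tL^2_{dr}}\lesssim\|c\|_{L^2(J)}$.
\end{lemma}

\begin{proof}
Let $\lambda\ge0$. The function $v=T_\lambda c$ solves
\[
v_{tt}-v_{rr}+(m^2+\Lambda r^{-2})v=2i\nu r^{-1}v_t .
\]
Therefore
\[
\mathcal E_R(t)=\int_0^R\big(|v_t|^2+|v_r|^2+(m^2+\Lambda r^{-2})|v|^2\big)dr
\]
has derivative $2\operatorname{Re}(\bar v_tv_r)(t,R)$. It tends to $0$ as $t\to-\infty$, by the Riemann--Lebesgue lemma and dominated convergence. By Plancherel's theorem,
\[
\mathcal E_R(t)\le4\pi\|E\phi_\lambda(\cdot,R)c\|_{L^2}\|\phi_\lambda'(\cdot,R)c\|_{L^2}.
\]
Letting $R\to\infty$ and using \eqref{asy}, which is uniform on $J$ for fixed $\lambda$, we find $\mathcal E_\infty(t)\lesssim M^2\|c\|^2$. Since $T_\lambda c=i\partial_tT_\lambda(c/E)$, the claim follows. For $\lambda=\gamma_1-1$ we use \eqref{rec}, whose prefactor is $\sim1/M$, and the bounds just obtained on $v$, $v_r$ and $v/r$ for the order $\gamma_1$.
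\end{proof}

Let $\|v\|_X=\|r^{-1}v\|_{L^p_tL^q_{r^2dr}}$.

\begin{lemma}\label{Lrad}
Assume \eqref{range}. Set $B=M^{s_1}$ for high energies and $B=N^{\min(s_0,0)}$ for low energies. Then, for $\lambda\in\mathcal L$ and $\|c\|_{L^2(J)}=1$,
\begin{align}
\|1_{r\le A/M}T_\lambda c\|_X&\le C_A\,w_{1/M}(2+\lambda)^{-1}M^{s_1},\label{r1}\\
\|1_{r\ge1/M}T_\lambda c\|_X&\lesssim B,\label{r2}\\
\|1_{r\ge1/M}(T_\lambda-T_\ell)c\|_X&\lesssim(1+\ell)^{-2/p}B\qquad\text{if \eqref{close} holds.}\label{r3}
\end{align}
For low energies and $\nu<0$, estimate \eqref{r2} holds with $N^{s_0}$ in place of $B$.
\end{lemma}

\begin{proof}
Let $v=T_\lambda c$.

\emph{Step 1: the origin.} We have $\sup_{[R,2R]}|v|^2\lesssim R^{-1}\int_R^{2R}(|v|^2+r^2|v_r|^2)dr$. By Plancherel's theorem and Lemma \ref{Lode}(1), for $2R\le A/M$,
\[
\|1_{[R,2R]}r^{-1}v\|_{L^2_tL^q_{r^2dr}}\le C_A\,w_{1/M}(2+\lambda)^{-1}R^{3/q-1}(MR)^{\min(1,\lambda+1)} .
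\]
The total power of $R$ is positive because $q<q(\nu)$; if $\lambda\ge0$, then $q<\infty$ suffices. The dyadic sum yields $M^{1-3/q}$, and Bernstein's inequality in $t$ costs at most $M^{1/2-1/p}$. This proves \eqref{r1}.

\emph{Step 2: one shell.} Let $R\ge1/M$. The Gagliardo--Nirenberg inequality and $\theta\le2/p\le1$ give
\[
\|v\|_{L^q(R,2R)}\lesssim P(R)^\theta\|v\|_{L^2(R,2R)}^{1-\theta}\|v\|_R^\theta\le P(R)^\theta\|v\|_{L^2(R,2R)}^{1-2/p}\|v\|_R^{2/p}.
\]
By Plancherel's theorem and Lemma \ref{Lode}(2), $\int\|v(t)\|_R^2dt\lesssim w_R\tau_R$. With Lemma \ref{Len} we obtain
\[
\|1_{[R,2R]}v\|_X\lesssim w_R^{1/p}B_R,\qquad B_R=M^{1/p}R^{1/p-2\theta}P(R)^{\theta-1/p}.
\]
For $(T_\lambda-T_\ell)c$, Lemma \ref{Lode}(3) gives in the same way the bound $(1+\ell)^{-2/p}B_R$.

\emph{Step 3: the sum over $R=2^j/M$, $j\ge0$.} For high energies $B_R\sim M^\theta R^{1/p-2\theta}$, and the sum is $\lesssim M^{s_1}$.

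For low energies, $P\ge N$ gives $\sum_{R\ge1/N}B_R\lesssim N^{s_0}$, while $P\ge R^{-1/2}$ gives
\[
B_R\lesssim R^{\frac3{2p}-\frac{5\theta}2}\lesssim R^{-s_0}.
\]
If $s_0\ge0$, the first exponent is at most $-\theta/4$, so $\sum B_R\lesssim1$. If $s_0<0$, then $\sum_{R\le1/N}R^{-s_0}\lesssim N^{s_0}$. Finally, if $\nu<0$, then $w_R\lesssim(NR)^2$. Since $2/p>s_0$, we get $\sum_{R\le1/N}w_R^{1/p}B_R\lesssim N^{s_0}$.
\end{proof}

To prove Theorem \ref{T3}, expand \eqref{rep} in an orthonormal basis of spherical harmonics. As $p,q\ge2$, its norm in $L^p_tL^q_{r^2dr}L^2_\omega$ is at most the $\ell^2$ sum of the $X$ norms of the coefficients. These are bounded by \eqref{r1} and \eqref{r2}. For the last assertion, note that $w_{1/M}\sim N^2\lesssim N^{s_0}$ at low energies when $\nu<0$.\qed

\section{The model flow}\label{S3}

Let $\chi(E)=\chi_0((E-m)/\mu)$, where $\chi_0\in C_c^\infty(\frac12,4)$ is real and equal to $1$ on $[1,2]$. For $c\in\mathcal K$ we set
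\[
Uc(t,x)=U(t)c(x)=\frac1r\sum_{\ell\ge0}T_\ell(\chi c_\ell).
\]
By Lemma \ref{Len}, $\|U(t)\|_{\mathcal K\to L^2}\lesssim1$. By \eqref{ode}, away from the origin,
\begin{equation}\label{ell}
-\Delta Uc=U(\p^2c)+\frac{2\nu}{|x|}U(Ec).
\end{equation}
This section is devoted to the following result.

\begin{proposition}\label{Pmod}
Let $2\le p,q<\infty$ and $1/p=\sigma\theta$, where $1\le\sigma\le\frac32$ if $m=1$ and $\sigma=1$ if $m=0$. There is a constant $A=A(\nu)\ge1$ such that
\[
\|1_{|x|\ge A/M}\,Uc\|_{L^p_tL^q_x}\lesssim M^{s_2}\|c\|_{\mathcal K}.
\]
\end{proposition}

\subsection{Preliminaries}
We rely on three known results.

\emph{Keel--Tao} \cite{KT}. Let $W(t)$ be uniformly bounded operators from a Hilbert space to $L^2$, with $\|W(t)W(t')^*\|_{L^1\to L^\infty}\le D|t-t'|^{-\sigma}$. Then $\|W(t)c\|_{L^p_tL^q_x}\lesssim D^\theta\|c\|$ whenever $1/p=\sigma\theta$, $p\ge2$ and $2\le q<\infty$.

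\emph{Fujiwara} \cite{Fu}. Let $V\in C^\infty(\R^3;\R)$ have bounded derivatives of every order $\ge2$. Then $\|e^{it(\Delta/2-V)}\|_{L^1\to L^\infty}\le C_V|t|^{-3/2}$ for $0<|t|\le\delta_V$, with some $\delta_V>0$.

\emph{Hostler--Pratt} \cite{HP,Ho}. Let
\[
a=\tfrac12(|x|+|y|+|x-y|),\qquad b=\tfrac12(|x|+|y|-|x-y|),
\]
and let $\mathrm P_\ell$ be the Legendre polynomials. Then
\begin{equation}\label{host}
\begin{split}
\mathcal G(E,x,y)&:=\sum_{\ell\ge0}\frac{2\ell+1}{4\pi}\,\frac{\phi_\ell(|x|)\phi_\ell(|y|)}{|x||y|}\,\mathrm P_\ell\Big(\frac{x\cdot y}{|x||y|}\Big)\\
&=\frac{\phi_0(a)\phi_0'(b)-\phi_0'(a)\phi_0(b)}{4\pi(a-b)} .
\end{split}
\end{equation}
Both expressions equal $E$ times the imaginary part of the outgoing Green function of $-\Delta-2\nu E/|x|-\p^2$: the first is its partial wave expansion, the second its closed form.

The kernel of $U(t)U(t')^*$ is $K(t-t',x,y)$, where
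\[
K(t,x,y)=\int e^{-itE}\chi(E)^2\,\mathcal G(E,x,y)\,dE .
\]
It is enough to estimate $Uc$ on each octant of $\R^3$. If $x,y$ lie in the same octant, then $4ab=2(|x||y|+x\cdot y)\ge2|x||y|$, whence
\begin{equation}\label{ab}
1\le\frac a{\max(|x|,|y|)}\le2,\qquad\frac14\le\frac b{\min(|x|,|y|)}\le1 .
\end{equation}

By \eqref{host} we only need to describe the oscillations of $\phi_0$. Let $\xi=(\p^2+2\nu E/r)^{1/2}$, so that
\begin{equation}\label{xi}
\partial_E\xi=\frac{E+\nu/r}{\xi},\qquad\partial_E^2\xi=-\frac{m^2+\nu^2/r^2}{\xi^3}.
\end{equation}
The next lemma is proved in Subsection \ref{A2}.

\begin{lemma}\label{Lwkb}
There are $\epsilon>0$ and $C_0\ge2$, depending only on $\nu$, with the following property. Let $r_*=C_0/M$ if $\nu>0$, $r_*=C_0/\mu$ if $\nu<0$, and
\[
\Omega=\{(E,r)\in\C^2:\operatorname{dist}(E,J)<\epsilon\mu,\ |\arg r|<\epsilon,\ |r|>r_*/2\}.
\]
There are holomorphic functions $S,G_\pm,H_\pm$ on $\Omega$ such that, for real $(E,r)$, $S$ is real and
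\[
\phi_0=\sum_\pm e^{\pm iS}G_\pm,\qquad\phi_0'=\sum_\pm e^{\pm iS}H_\pm .
\]
On $\Omega$, with $P=P(|r|)$, we have
\[
\partial_rS=\xi,\qquad|\xi|\sim P,\qquad|G_\pm|\lesssim(M/P)^{1/2},\qquad|H_\pm|\lesssim(MP)^{1/2},
\]
and $|S|\lesssim N|r|$ if $|r|\ge1/\mu$. If $\nu>0$, then $|\xi|\sim P$ for all $r>0$, and $S=\int_0^r\xi$.
\end{lemma}

We insert this in \eqref{host}. For $a>b\ge r_*$, the kernel $K$ becomes a sum of four integrals
\[
I=\int e^{-itE\pm i\Phi(E)}\chi(E)^2g(E)\,dE .
\]
Two of them are \emph{direct}, with $\Phi=S(a)-S(b)$, and for these we set $L=a-b$. The other two are \emph{reflected}, with $\Phi=S(a)+S(b)$, and for these we set $L=a$. In both cases $g$ is holomorphic in the $\epsilon\mu$-neighbourhood of $J$, where
\begin{equation}\label{amp}
|g|\lesssim g_0:=\frac ML\Big(\frac{P(b)}{P(a)}\Big)^{1/2}.
\end{equation}
This is immediate except for the reflected terms with $a-b\le\epsilon b/4$. In that case the numerator $G_\pm(a)H_\pm(b)-H_\pm(a)G_\pm(b)$ vanishes at $a=b$, and Cauchy's estimate in $a$ gives \eqref{amp}.

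Suppose that $|\partial_E\Phi|\le T$ in the $\epsilon\mu/2$-neighbourhood of $J$. Then on $J$ we have $|\partial_E^j(\chi^2g)|\lesssim g_0\mu^{-j}$ and $|\partial_E^{j+1}\Phi|\lesssim T\mu^{-j}$. The trivial bound, van der Corput's lemma and two integrations by parts give
\begin{align}
|I|&\lesssim g_0\min\Big\{\mu,\ \big(\inf_J|\partial_E^2\Phi|\big)^{-1/2}\Big\}&&\text{for all }t,\label{I1}\\
|I|&\lesssim g_0\,\mu\,(1+\mu|t|)^{-2}&&\text{for }|t|\ge2T.\label{I2}
\end{align}

\subsection{The far region}

\begin{lemma}\label{Lfar}
Let $A$ be large and $\sigma$ as in Proposition \ref{Pmod}. If $x,y$ lie in the same octant and $|x|,|y|\ge A/\mu$, then
\[
|K(t,x,y)|\lesssim M^{1+\sigma}|t|^{-\sigma}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume $x\ne y$. By \eqref{ab} we have $b\ge A/(4\mu)\ge C_0/\mu$, so $P(a)\sim P(b)\sim N$ and $g_0\sim M/L$. We shall use that
\begin{equation}\label{tail}
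MN\mu(1+\mu|t|)^{-2}\le M^{3/2}\mu^{3/2-\sigma}|t|^{-\sigma}\le M^{1+\sigma}|t|^{-\sigma}.
\end{equation}

\emph{Step 1: direct terms with $a-b\le1/N$.} Their sum contributes $Z(a)/(4\pi(a-b))$ to $\mathcal G$, where
\[
Z(z)=\sum_\pm e^{\pm i(S(z)-S(b))}\big(G_\pm(z)H_\mp(b)-H_\pm(z)G_\mp(b)\big).
\]
Since $b\ge A/(4N)$, the function $Z$ is holomorphic and $O(M)$ for $|z-b|\le2/N$ and $\operatorname{dist}(E,J)<\epsilon\mu$. Moreover $Z(b)=0$. Hence $Z(a)/(a-b)=O(MN)$, and we conclude by \eqref{I2} with $\Phi=0$ and by \eqref{tail}.

\emph{Step 2: the other terms, $\sigma=1$.} Now $L\ge1/N$. We can take $T=CML/N$: for direct terms this follows from \eqref{xi}, and for reflected terms from $|S|\lesssim N|r|$ and Cauchy's estimate. If $|t|\ge2T$, then \eqref{I2} and \eqref{tail} give the claim for every $\sigma$. If $|t|\le2T$, then $1/L\lesssim M/(N|t|)$, and
\[
|I|\lesssim M\mu/L\lesssim MN|t|^{-1}\le M^2|t|^{-1}.
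\]

\emph{Step 3: $m=1$, $\sigma=3/2$ and $|t|\le2T$.} It suffices to show that
\begin{equation}\label{vdc}
|I|\lesssim\frac ML\Big(\frac{N^3}L\Big)^{1/2},
\end{equation}
since the right side is $\lesssim M^{5/2}|t|^{-3/2}$. For direct terms, \eqref{xi} gives $-\partial_E^2\Phi\ge\int_b^a\xi^{-3}\gtrsim LN^{-3}$, and we apply \eqref{I1}.

For reflected terms put $r_2=C_0/\mu$ and write $\Phi=2S(r_2)+\int_{r_2}^a\xi+\int_{r_2}^b\xi$. By Cauchy's estimate, $|\partial_E^2S(r_2)|\lesssim N\mu^{-3}=N^{-3}M^2/\mu$. Hence $-\partial_E^2\Phi\gtrsim aN^{-3}$ as soon as $a\ge C_1M^2/\mu$, with $C_1$ independent of $A$, and then \eqref{vdc} follows. For low energies this condition always holds if $A\ge4C_1$. For high energies, if it fails then $a\lesssim M$. In that case $\mu\lesssim(N^3/a)^{1/2}$, and \eqref{vdc} follows from the trivial bound in \eqref{I1}.

Intermediate values of $\sigma$ are obtained by taking geometric means.
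\end{proof}

We now fix $A\ge32C_0$ for which the lemma holds. The theorem of Keel and Tao, applied on each octant, gives
\begin{equation}\label{far}
\|1_{|x|\ge A/\mu}\,Uc\|_{L^p_tL^q_x}\lesssim M^{(1+\sigma)\theta}\|c\|=M^{s_2}\|c\|.
\end{equation}
For high energies $A/\mu\le2A/M$, so Proposition \ref{Pmod} holds in that case, with $2A$ in place of $A$.

\subsection{The threshold region (end of the proof of Proposition \ref{Pmod})}
Let $\mu<1$. We consider the shells $\Sigma_R=\{R\le|x|\le2R\}$, with $R$ dyadic and $A/8\le R\le2A/\mu$. For these radii
\[
\mu\lesssim R^{-1},\qquad P(R)\sim R^{-1/2},\qquad\tau_R\sim R^{3/2}.
\]
By Lemma \ref{Lode}(2) and Plancherel's theorem,
\begin{equation}\label{LE}
\|Uc\|_{L^2_tL^2(\Sigma_R)}+R^{1/2}\|\partial_rUc\|_{L^2_tL^2(\Sigma_R)}\lesssim w_R^{1/2}R^{3/4}\|c\|,
\end{equation}
and likewise on the adjacent shells. By density we may assume that only finitely many $c_\ell$ are nonzero.

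\emph{Step 1: one shell.} We claim that
\begin{equation}\label{shell}
\|Uc\|_{L^2_tL^6(\Sigma_R)}\lesssim w_R^{1/2}\|c\|.
\end{equation}
As in \cite{ST,BGT}, we glue short time estimates by means of local energy decay. Let $V$ be as in Fujiwara's theorem. Apply the endpoint estimate of Keel and Tao and Duhamel's formula on an interval of length $\delta_V$, starting from a time at which $\|z(t)\|_{L^2}$ does not exceed its mean. Summing the squares over such intervals, we get
\begin{equation}\label{fuj}
\|z\|_{L^2_tL^6_x}\le C_V\big(\|z\|_{L^2_{t,x}}+\|(i\partial_t+\tfrac12\Delta-V)z\|_{L^2_{t,x}}\big).
\end{equation}

Let $\zeta$ be a smooth radial cutoff supported in $\{\frac12<|x|<4\}$ and equal to $1$ on $\Sigma_1$. Let $\tilde\zeta\in C_c^\infty(\R^3\setminus0)$ equal $1$ on the support of $\zeta$. The potentials
\[
V_R(y)=-\nu R^{3/4}|y|^{-1}\tilde\zeta(R^{-1/4}y),\qquad R=1,2,4,\dots,
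\]
satisfy $|\nabla^jV_R|\le C_jR^{1/2-j/4}$. A sum of translates of them with disjoint supports is therefore a single potential to which \eqref{fuj} applies. Rescaling by $x=R^{3/4}y$, $t=R^{3/2}t'$, we obtain, uniformly in $R$ and for $z$ supported in $R/2\le|x|\le 4R$ where $\tilde\zeta(x/R)=1$,
\begin{equation}\label{fuj2}
\|z\|_{L^2_tL^6_x}\lesssim R^{-3/4}\|z\|_{L^2_{t,x}}+R^{3/4}\Big\|\Big(i\partial_t+\frac12\Delta+\frac\nu{|x|}\Big)z\Big\|_{L^2_{t,x}}.
\end{equation}

We take $z=\zeta(x/R)e^{it}Uc$. Since $\p^2=2(E-1)+(E-1)^2$, identity \eqref{ell} gives
\[
\Big(i\partial_t+\frac12\Delta+\frac\nu{|x|}\Big)e^{it}Uc=-e^{it}\Big(\frac12U\big((E-1)^2c\big)+\frac\nu{|x|}U\big((E-1)c\big)\Big).
\]
On $J$ we have $E-1\lesssim1/R$. By \eqref{LE}, the $L^2_{t,x}$ norm of the right side on the support of $z$ is $\lesssim R^{-2}w_R^{1/2}R^{3/4}\|c\|$. Again by \eqref{LE}, the commutator $[\Delta,\zeta(x/R)]Uc$ has norm $\lesssim R^{-3/2}w_R^{1/2}R^{3/4}\|c\|$. Thus \eqref{fuj2} yields \eqref{shell}.

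\emph{Step 2: summation of the shells.} We claim that
\begin{equation}\label{sum}
\sum_R\|Uc\|_{L^2_tL^6(\Sigma_R)}^2\lesssim\|c\|^2 .
\end{equation}
If $\nu<0$ this follows from \eqref{shell}, because $\sum_Rw_R\lesssim1$.

Let $\nu>0$. Fix an octant $O$ and put $U_R=1_{\Sigma_R\cap O}U$. Let $R\ge16R'$, $x\in\Sigma_R\cap O$ and $y\in\Sigma_{R'}\cap O$. By \eqref{ab}, $a\sim a-b\sim R$, $b\sim R'$ and $b\ge r_*$. So for all four integrals
\[
g_0\sim R^{-1}(R/R')^{1/4}.
\]
Here $S=\int_0^r\xi$, and $|\xi|\sim r^{-1/2}$ for $0<r\le a$. By \eqref{xi}, both phases satisfy
\[
|\partial_E\Phi|\lesssim\int_0^a(1+r^{-1})r^{1/2}dr\lesssim R^{3/2},\qquad-\partial_E^2\Phi\ge\int_b^a\xi^{-3}dr\gtrsim R^{5/2},
\]
the first bound for complex $E$ and the second on $J$. Using \eqref{I1} for $|t|\lesssim R^{3/2}$ and \eqref{I2} otherwise, we find
\[
\int_\R\sup_{x,y}|K(t,x,y)|\,dt\lesssim g_0\big(R^{3/2}R^{-5/4}+1\big)\lesssim R^{-1/2}R'^{-1/4}.
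\]
By Young's inequality this bounds the norm of $U_RU_{R'}^*:L^2_tL^1_x\to L^2_tL^\infty_x$. By \eqref{LE}, its norm on $L^2_{t,x}$ is $\lesssim(RR')^{3/4}$. Interpolation gives
\[
\|U_RU_{R'}^*\|_{L^2_tL^{6/5}_x\to L^2_tL^6_x}\lesssim\big(R^{-1/2}R'^{-1/4}\big)^{2/3}(RR')^{1/4}=(R'/R)^{1/12}.
\]
For $R'\le R<16R'$ the same bound follows from \eqref{shell}. By Schur's test,
\[
\Big\|\sum_RU_R^*f_R\Big\|_{\mathcal K}^2\lesssim\sum_R\|f_R\|^2_{L^2_tL^{6/5}_x},
\]
which is the dual form of \eqref{sum} on $O$.

\emph{Step 3: conclusion.} By \eqref{sum}, $U$ is bounded from $\mathcal K$ to $L^2_tL^6(\bigcup_R\Sigma_R)$. By \eqref{ell}, so is $\Delta U$. On concentric balls of radii $1$ and $2$ we have the interior elliptic estimate
\[
\|f\|_{L^\infty(B_1)}\lesssim\|f\|_{L^6(B_2)}+\|\Delta f\|_{L^6(B_2)}.
\]
Hence, on the region $A/2\le|x|\le A/\mu$, the norms of $Uc$ in $L^2_tL^\infty_x$, $L^2_tL^6_x$ and $L^\infty_tL^2_x$ are all $\lesssim\|c\|$. H\"older's inequality gives the same bound in $L^p_tL^q_x$ whenever $p\ge2$ and $\theta\le1/p\le3\theta/2$. Together with \eqref{far}, this proves Proposition \ref{Pmod}.\qed

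\section{Dirac--Coulomb: proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

\subsection{Strichartz estimates}
By Subsection \ref{Sloc} we may assume that $u=u_\mu$ and that $(p,q)$ is as in Proposition \ref{Pmod}, with $q<q(\nu)$. Then $s_0\ge0$ and $s_1\le s_2$. It suffices to bound a function $v$ of the form \eqref{rep} by $CM^{s_2}\|u_0\|_{L^2}$.

Let $Y_{\ell j}$ be orthonormal spherical harmonics of degree $\ell$. The embedding $H^{2\theta}(\mathbb S^2)\subset L^q(\mathbb S^2)$ and Minkowski's inequality give
\begin{equation}\label{sob}
\Big\|\frac1r\sum_{\ell,j}v_{\ell j}(t,r)Y_{\ell j}(\omega)\Big\|_{L^p_tL^q_x}^2\lesssim\sum_{\ell,j}\big((1+\ell)^{2\theta}\|v_{\ell j}\|_X\big)^2 .
\end{equation}
Since $2\theta\le2/p\le1$, the loss $(1+\ell)^{2\theta}$ is absorbed by each of three gains: the factor $(2+\lambda_\ell)^{-1}$ in \eqref{r1}, the factor $(1+\ell)^{-2/p}$ in \eqref{r3}, and the factor $(1+\ell)^{-1}$ in \eqref{rep}. With $A$ as in Proposition \ref{Pmod}, and since $\chi c=c$, Lemma \ref{Lrad} therefore yields
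\[
\|1_{|x|\le A/M}\,v\|_{L^p_tL^q_x}+\|1_{|x|\ge A/M}(v-Uc)\|_{L^p_tL^q_x}\lesssim M^{s_1}\|u_0\|_{L^2}.
\]
Proposition \ref{Pmod} bounds the remaining term $1_{|x|\ge A/M}Uc$. This proves \eqref{main}.

\subsection{Necessity of the conditions}
Assume that \eqref{main} holds.

Take $u_0$ in a single sector with $k=-1$, with a nonzero spectral profile in $C_c^\infty(m,\infty)$. Then $|u(t,x)|=r^{\gamma_1-1}(|h(t)|+O(r))$ as $r\to0$, where $h$ is the Fourier transform of a nonzero integrable function. If $q\ge q(\nu)$, then $u(t)\notin L^q$ on the nonempty open set $\{h\ne0\}$. Hence $q<q(\nu)$.

Next, \eqref{main} holds with the same constant for the translates $\D^y=\D_0-\nu/|x-y|$. For $\varphi\in C_c^\infty$ we have $\D^y\varphi\to\D_0\varphi$ as $|y|\to\infty$, so $\D^y\to\D_0$ in the strong resolvent sense. Apply the estimate to $\kappa(\D^y)f$, with $\kappa\in C_c(m,\infty)$. By Fatou's lemma, \eqref{main} holds for free solutions of positive energy with compact Fourier support in $\R^3\setminus0$.

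We test it on the usual wave packets. Suppose that $\sqrt{m^2+|\cdot|^2}$ is within $O(1/T)$ of an affine function on a frequency box of volume $\mathcal V$. The corresponding $L^2$-normalized packet has $L^p_tL^q_x$ norm $\gtrsim T^{1/p}\mathcal V^\theta$.
\begin{itemize}
\item A cube of side $n\to\infty$ at distance $\sim n$ from the origin has $T=1/n$. It gives $s\ge s_1$.
\item The box $[n,2n]\times[0,1]^2$ has $T=n$. It gives $s\ge s_2$.
\item If $m>0$, a cube of side $1/n$ at distance $\sim1/n$ has $T=n^2$. It gives $2/p\le3\theta$.
\end{itemize}
If $m=0$, scaling forces $s=s_1$, and then $s\ge s_2$ means $1/p\le\theta$. These are the stated conditions.\qed

\appendix
\section{Auxiliary estimates}

\subsection{Estimates on Coulomb wave functions (proof of Lemma \ref{Lode})}\label{A1}\

{\bf Proof of (1).} We have $F_\lambda=C_\lambda(\eta)\rho^{\lambda+1}\sum_{j\ge0}a_j\rho^j$, where $a_{-1}=0$, $a_0=1$ and
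\[
j(j+2\lambda+1)a_j=2\eta a_{j-1}-a_{j-2}.
\]
Since $j+2\lambda+1\gtrsim j$ and $|\eta|\ge|\nu|$, induction gives $|a_j|\le(C|\eta|)^j/j!$. For $\lambda\le1$, Stirling's formula gives $C_\lambda(\eta)\lesssim|\eta|^{\lambda+1/2}e^{-\pi\max(\eta,0)}$. Moreover
\[
\frac{C_{\lambda+1}(\eta)}{C_\lambda(\eta)}=\frac{|\lambda+1+i\eta|}{(\lambda+1)(2\lambda+3)}\lesssim\frac{|\eta|}{\lambda+2}.
\]
As $|\eta|\rho=|\nu|Er$ and $E/\p=|\eta/\nu|$, we obtain for $Mr\le A$
\[
|\phi_\lambda|+r|\phi_\lambda'|\le C_A\,e^{-\pi\max(\eta,0)}\,\frac{(\lambda+2)(CMr)^{\lambda+1}}{\Gamma(\lambda+2)} .
\]
If $\nu<0$, then $\eta\sim(M/\mu)^{1/2}$, so $e^{-\pi\eta}\lesssim\mu/M=w_{1/M}$. This proves (1).

\medskip
{\bf Proof of (2) and (3).} For $r\ge1/M$ we have $|Q_{\gamma_1}|+r^{-2}\lesssim P^2\lesssim M^2$. So \eqref{rec} and its derivative give $\|\phi_{\gamma_1-1}\|_R\lesssim\|\phi_{\gamma_1}\|_R$, and we may assume $\lambda\ge0$. In (3) we may assume $\ell\ge3$, since the other cases follow from (2).

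Let $r_0=r_0(\lambda)\ge0$ be the largest root of $r^2Q_\lambda=\p^2r^2+2\nu Er-\Lambda$, and let $r_1=\max(2r_0,1/M)$. For $r\ge2r_0$ the negative terms of $Q=Q_\lambda$ add up to at most half of the positive ones. Hence
\begin{equation}\label{osc}
Q\sim P^2,\qquad r|Q'|+r^2|Q''|\lesssim P^2,\qquad rP\gtrsim1+\lambda\qquad\text{for }r\ge r_1 .
\end{equation}
Since $rP^2$ is increasing,
\begin{equation}\label{int}
\int_r^\infty\frac{ds}{s^2P(s)}\le\frac2{rP(r)} .
\end{equation}
If $\nu<0$, then $r_0\ge2|\nu|E/\p^2\gtrsim1/\mu$. So in all cases $\min(1,R/r_0)\lesssim w_R$.

In (3) we have $0\le\ell(\ell+1)-\lambda(\lambda+1)\le4$. The difference $y=\phi_\lambda-\phi_\ell$ therefore solves
\begin{equation}\label{diff}
y''+Q_\ell y=f,\qquad|f|\le4r^{-2}|\phi_\lambda| .
\end{equation}
Also $r_0(\ell)/2\le r_0(\lambda)\le r_0(\ell)$, because $r_0$ is a nonnegative, increasing and concave function of $\Lambda$. When dealing with (3), $r_0$ and $r_1$ refer to the order $\ell$. We distinguish three sectors.

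\medskip
\emph{Sector $R\ge r_1$.} Let $y''+Qy=f$. Put $z=Q^{1/4}y$, and denote $Q^{-1/2}\partial_r$ by a dot. Then
\[
\ddot z+z=Q^{-3/4}f-Q^{-3/4}(Q^{-1/4})''z .
\]
By \eqref{osc}, the quantity $\mathcal N=(z^2+\dot z^2)^{1/2}$ satisfies
\[
\mathcal N\sim P^{1/2}|y|+P^{-1/2}|y'|,\qquad|\mathcal N'|\lesssim P^{-1/2}|f|+r^{-2}P^{-1}\mathcal N .
\]
Gronwall's lemma and \eqref{int} give
\[
\mathcal N(r)\lesssim\mathcal N(\infty)+\int_r^\infty P^{-1/2}|f|\,ds,\qquad r\ge r_1 .
\]
For $y=\phi_\lambda$ we have $f=0$, and $\mathcal N(\infty)=E^{1/2}$ by \eqref{asy}. Thus $\mathcal N\lesssim M^{1/2}$, which gives (2).

For $y=\phi_\lambda-\phi_\ell$ we have $\mathcal N(\infty)\le E^{1/2}|\vartheta_\lambda-\vartheta_\ell|\lesssim M^{1/2}/\ell$, because
\[
|\partial_\lambda\vartheta_\lambda|\le\frac\pi2+\sum_{j\ge1}\frac{|\eta|}{(j+\lambda)^2+\eta^2}\le\pi .
\]
By \eqref{diff}, the bound on $\phi_\lambda$ and \eqref{int}, the source term contributes at most $CM^{1/2}/(rP)\lesssim M^{1/2}/\ell$. Thus $\mathcal N\lesssim M^{1/2}/\ell$, which gives (3).

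\medskip
In the two remaining sectors $1/M\le R<r_1$, so that $r_1=2r_0$.

\emph{Sector $r_0/32\le R<r_1$.} We use an identity in which the Coulomb term cancels:
\[
\big(r(y'^2+Qy^2)\big)'=y'^2+(\p^2+\Lambda r^{-2})y^2+2rfy' .
\]
For our functions the boundary term at $0$ vanishes. Hence, for any $r_3\ge r_1$,
\begin{equation}\label{vir}
\int_0^{r_3}\big(y'^2+(\p^2+\Lambda r^{-2})y^2\big)dr\lesssim r_3P(r_3)\mathcal N(r_3)^2+\int_0^{r_3}r^2f^2dr .
\end{equation}
We take $r_3=4r_0$. Since $2|\nu|E/r_0=|\p^2-\Lambda r_0^{-2}|$, we have $\p^2+\Lambda r^{-2}\gtrsim P(r_0)^2$ on $(0,r_3)$. For $y=\phi_\lambda$ the right side of \eqref{vir} is $\lesssim Mr_0P(r_0)$, so
\begin{equation}\label{turn}
\int_0^{4r_0}\big(\phi_\lambda^2+P(r_0)^{-2}\phi_\lambda'^2\big)dr\lesssim\tau_{r_0}.
\end{equation}
This gives (2).

For (3), we first apply \eqref{vir} to $\phi_\lambda$ with $r_3=4r_0(\ell)$. It shows that the source in \eqref{diff} satisfies
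\[
\int_0^{r_3}r^2f^2dr\le16\int_0^{r_3}r^{-2}\phi_\lambda^2\,dr\lesssim\ell^{-2}Mr_0P(r_0).
\]
We then apply \eqref{vir} to $\phi_\lambda-\phi_\ell$, and obtain \eqref{turn} for this function with an extra factor $\ell^{-2}$.

\medskip
\emph{Sector $R\le r_0/32$.} By the triangle inequality, both (2) and (3) follow if we show that
\begin{equation}\label{deep}
\|\phi_\lambda\|_R^2\lesssim(1+\lambda)^{-2}\,\frac R{r_0}\,\tau_R\qquad\text{for }\frac1M\le R\le\frac{r_0}{16},\quad r_0=r_0(\lambda).
\end{equation}
On $(0,r_0]$ we have $Q\le0$, so $\phi=\phi_\lambda$ is positive, increasing and convex. By \eqref{turn}, $\phi(r_0/2)^2\lesssim M/P(r_0)$.

Since $r^2Q$ is convex, $r^2Q\le-\Lambda/2$ on $(0,r_0/2]$. Let $n\ge1$ solve $n(n-1)=\Lambda/2$. The function $r^n\phi'-nr^{n-1}\phi$ vanishes at $0$ and is nondecreasing on $(0,r_0/2]$. Hence $\phi/r^n$ is nondecreasing there. For $r\le2R$, convexity then gives
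\[
\phi(r)+r\phi'(r)\le\phi(2r)\le(8R/r_0)^n\phi(r_0/2).
\]
Using $RP(R)\ge1$ and $P(R)\le(r_0/R)^{1/2}P(r_0)$, we obtain
\[
\|\phi\|_R^2\lesssim(8R/r_0)^{2n-1/2}\tau_R\lesssim4^{-n}(R/r_0)\tau_R .
\]
As $n\ge\lambda/\sqrt2$, this proves \eqref{deep}.\qed

\subsection{The wave of order zero (proof of Lemma \ref{Lwkb})}\label{A2}
We use the Liouville--Green method in the complex domain \cite[Chapter 6]{Ol}. Write $\rho=\p r$, and let $\hat\eta=|\nu|E/\p$ be the holomorphic extension of $|\eta|$. Define
\[
S=\sqrt{\rho^2-2\eta\rho}-\eta\log\frac{\rho-\eta+\sqrt{\rho^2-2\eta\rho}}{\hat\eta}.
\]
On $\Omega$ the ratio $\rho/\hat\eta$ has argument $O(\epsilon)$ and modulus $\sim\mu|r|$, which is large if $\nu<0$. So $S$ is holomorphic, $\partial_rS=\xi$, and $|S|\lesssim N|r|$ for $|r|\ge1/\mu$. If $\nu>0$, then $S$ vanishes at $r=0$. For real $E$ and $r\to+\infty$,
\begin{equation}\label{Sinf}
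S=\rho-\eta\log2\rho+\eta\log\hat\eta-\eta+o(1).
\end{equation}

Let $(E,r)\in\Omega$ and $s\in r+i[0,\infty)$. If $\nu>0$, both terms of $\xi(s)^2=\p^2+2\nu E/s$ have argument in $[-\frac\pi2-C\epsilon,C\epsilon]$. If $\nu<0$ and $C_0$ is large, then $|2\nu E/s|\le|\p|^2/2$. In both cases
\[
|\xi(s)|\sim P(|s|),\qquad\operatorname{Re}\xi(s)>0 ;
\]
for $\nu>0$ no lower bound on $|s|$ is needed. It follows that $|\exp(2i\int_r^s\xi)|\le1$. Moreover $W=\xi^{-1/2}(\xi^{-1/2})''$ satisfies, as in \eqref{int},
\[
\int_r^{r+i\infty}|W|\,|ds|\lesssim\frac1{|r|P(|r|)}\lesssim1 .
\]
The Volterra equation
\[
h(r)=1+\frac1{2i}\int_r^{r+i\infty}\Big(1-e^{2i\int_r^s\xi}\Big)W(s)h(s)\,ds
\]
can therefore be solved by iteration. Its solution is holomorphic on $\Omega$, and
\[
|h-1|+|h'/\xi|\lesssim(|r|P(|r|))^{-1}.
\]
Differentiating twice shows that $y=\xi^{-1/2}e^{iS}h$ solves $y''+\xi^2y=0$. Comparing \eqref{Sinf} with \eqref{asy}, we find for real $(E,r)$
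\[
\phi_0=E^{1/2}\operatorname{Im}(e^{i\delta}y),\qquad\delta=\frac1{2i}\log\frac{\Gamma(1+i\eta)}{\Gamma(1-i\eta)}-\eta\log\hat\eta+\eta .
\]
On $\Omega$ we have $|\hat\eta|\gtrsim1$ and $\arg\hat\eta=O(\epsilon)$. By Stirling's formula, $\delta$ is holomorphic and bounded there. It remains to set
\[
G_+=\frac1{2i}E^{1/2}e^{i\delta}\xi^{-1/2}h,\qquad G_-(E,r)=\overline{G_+(\bar E,\bar r)},\qquad H_\pm=\pm i\xi G_\pm+\partial_rG_\pm .
\]
The stated bounds follow from those on $h$, $h'$ and $\xi$.\qed

\end{document}
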